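\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbf{C}}
\def\R{\mathbf{R}}
\def\Q{\mathbf{Q}}
\def\Z{\mathbf{Z}}
\def\P{\mathbb{P}}
\def\cO{\mathcal{O}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\G{\mathsf{G}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\Cl}{Cl}

\title{Primitive automorphisms of Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a primitive automorphism of positive entropy of a variety of Calabi--Yau type either comes from an abelian variety, or lives in even dimension $n$ and has dynamical degrees $\lambda_p=\lambda_1^{\min(p,n-p)}$. It follows that no Calabi--Yau manifold of odd dimension $n\geq 5$ carries such an automorphism. This answers a question of Oguiso.
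\end{abstract}

\maketitle

\section{Introduction}

\subsection{Primitive automorphisms}
An automorphism $f$ of a complex projective variety $X$ of dimension $n$ is \emph{primitive} if it preserves no rational fibration $X\dashrightarrow B$ with $0<\dim B<n$. Its $p$-th dynamical degree $\lambda_p(f)$ is the growth rate of $(f^k)^*H^p\cdot H^{n-p}$, for $H$ ample, and $f$ has \emph{positive entropy} when $\lambda_1(f)>1$. One calls $f$ a \emph{Kummer example} if it is birationally conjugate to the map induced, on a finite quotient $A/G$ of an abelian variety, by an automorphism of $A$.

Besides Kummer examples, primitive automorphisms are found on hyperk\"ahler manifolds and on Hilbert schemes of surfaces. These have even dimension, and their dynamical degrees are powers of a single number. Our main result says that nothing else happens on varieties of Calabi--Yau type.

\begin{thm}\label{thm:main}
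Let $f$ be an automorphism of a normal complex projective variety $X$ of dimension $n$. Suppose that
\begin{itemize}
\item[(i)] $X$ is of Calabi--Yau type: there is an effective $\Q$-divisor $\Delta$ such that $(X,\Delta)$ is klt and $K_X+\Delta\equiv 0$;
\item[(ii)] $f$ is primitive and has positive entropy.
\end{itemize}
Then either $f$ is a Kummer example, or $n$ is even and
\[
\lambda_p(f)=\lambda_1(f)^{\min(p,\,n-p)}\qquad (0\leq p\leq n).
\]
\end{thm}

We do not assume that $\Delta$ is invariant, that the iterates of $f$ are primitive, or that one dynamical degree dominates the others.

A \emph{Calabi--Yau manifold} is a simply connected projective manifold with trivial canonical bundle and no nonzero holomorphic $p$-form for $0<p<n$.

\begin{cor}\label{cor:main}
Let $n\geq 2$.
\begin{enumerate}
\item There is a Calabi--Yau manifold of dimension $n$ with a primitive automorphism of positive entropy if and only if $n$ is even or $n=3$.
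\item If $n$ is prime to $30$, no simply connected projective manifold of Calabi--Yau type and of dimension $n$ has such an automorphism.
\end{enumerate}
\end{cor}

The examples in (1) are K3 surfaces for $n=2$; they are due to Oguiso and Truong for $n=3$ \cite{OT}, and to Oguiso for even $n\geq 4$ \cite{Og2}. Oguiso asked in the introduction of \cite{Og2} whether examples exist in odd dimension $n\geq 5$; see also \cite[Problem 1.1]{Og1}. Regularity matters here: by \cite{Og2}, primitive \emph{birational} transformations with $\lambda_1>1$ exist on Calabi--Yau manifolds of every dimension.

\begin{rem}
Surfaces with an automorphism of positive entropy were classified by Cantat \cite{Ca}. In higher dimension, and in response to a question of Bedford, Bayraktar and Cantat \cite{BC} and then Lesieutre \cite{Le} found obstructions on blow-ups and on threefolds. Theorem~\ref{thm:main} is an obstruction of another kind, valid in all dimensions. It covers the rationally connected varieties which satisfy (i). Oguiso's companion question, about arbitrary rationally connected manifolds of odd dimension $\geq 7$, is not settled here.
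\end{rem}

\subsection{Method}
Let $\theta$ be a nef class with $f^*\theta=\lambda_1(f)\theta$, and let $d$ be its numerical dimension. The point is to rule out $d<n/2$ on an irreducible Calabi--Yau variety $Y$. Since $\theta$ is irrational, semiampleness theorems such as \cite{OA2} do not apply to it. We study instead the polarizations $L=H+t\theta$, which $f$ distorts by a factor independent of $t$.

This bounded distortion forces the Seshadri constant of $L$ to have the largest possible order, $t^{d/n}$ (Section~\ref{sec:jets}). As a consequence $c_2(Y)$ is small with respect to $L$, and $\Sym^a\Omega_Y\otimes kL$ has many sections as long as $a/k\ll t^{1/2}$ (Section~\ref{sec:sym}). When $d<n/2$, a Wronskian on $\P(T_{Y\times Y})$ shows that these two scales are incompatible (Section~\ref{sec:wr}).

\begin{rem}
The last step adapts an idea from OpenAI's proof of nonvanishing \cite{OA1}: one compares the jets on a $\P^1$-bundle over $Y\times Y$ at a general point and above the diagonal. See also \cite{J1,J2}, and \cite{Xu} for jets on Calabi--Yau varieties. Here the tangent bundle takes the place of a line bundle, and no statement from these preprints is used. Gaps between local positivity invariants were used to produce fibrations in \cite{HK}, following \cite{EKL}. Other borrowed arguments are credited where they occur.
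\end{rem}

\section{Vertical divisors}

In this section we reduce Theorem~\ref{thm:main} to Theorem~\ref{thm:core} below.

\subsection{Degrees}
Let $X$ be a $\Q$-factorial projective variety, $H$ an ample divisor, and $f$ a pseudo-automorphism of $X$, that is, a birational map which is an isomorphism in codimension $1$. Let $\alpha,\beta\colon X'\to X$ resolve $f$, with $\beta=f\circ\alpha$. An \emph{eigenclass} of $f$ is a nonzero nef class $\theta\in N^1(X)_\R$ such that $\beta^*\theta=\lambda\,\alpha^*\theta$ for some $\lambda>1$. We also write $\theta$ for its pull-backs. Let $d$ be the largest integer with $\theta^d\neq 0$; then $1\leq d<n$. Put
\[
\deg D=D\cdot\theta^d\cdot H^{n-d-1}.
\]
An effective divisor is \emph{vertical} if its degree is $0$. For a prime divisor $D$, this means that $\theta|_D$ has numerical dimension $<d$. Hence $f$ permutes the vertical prime divisors.

Let $D$ be a pseudo-effective class on a smooth model of $X$, and $E$ a prime divisor of that model. Denote by $\sigma_E$ the asymptotic multiplicity along $E$ \cite[III.1]{Na}. Choose a big class $M$ and set
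\[
s_E(D)=\lim_{\delta\to 0^+}\ \inf_{t\geq 0}\ \sigma_E(D+\delta M+t\theta),\qquad P(D)=D-\sum_E s_E(D)E .
\]
Any two big classes dominate small multiples of each other, so $s_E$ does not depend on $M$. Since $s_E\leq\sigma_E$, the sum is finite and $P(D)$ is pseudo-effective. For a class on $X$, these quantities are defined by pulling back.

The next lemma is a birational form of an argument of Dinh and Sibony \cite{DS}.

\begin{lem}\label{lem:hodge}
Let $D$ be a pseudo-effective class on $X$ with $f^*D\equiv D$ and $\deg D=0$. Then $D\equiv\sum s_E(D)E$, the sum being over the prime divisors of $X$.
\end{lem}

\begin{proof}
The classes $P=P(D)$ on the smooth models of $X$ are compatible with push-forward. So $P$ can be intersected with $n-1$ nef classes living on any model.

These numbers are $f$-invariant. Indeed $\alpha^*D+F\equiv\beta^*D+F'$, where $F$ and $F'$ are effective and exceptional for both $\alpha$ and $\beta$. Taking $M=\alpha^*H$ gives $P(\alpha^*D+F)=P(\alpha^*D)$, and taking $M=\beta^*H$ gives $P(\beta^*D+F')=P(\beta^*D)$.

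By construction, $P$ is a limit of classes $M_i-t_i\theta$ with $M_i$ movable. Thus, if $\Pi$ is a product of $n-2$ nef classes and $D'$ is pseudo-effective,
\begin{equation}\label{eq:mov}
\theta\cdot D'\cdot\Pi=0\quad\Longrightarrow\quad P\cdot D'\cdot\Pi\geq 0 .
\end{equation}
We prove by descending induction on $j\leq d$ that $P\cdot\theta^j\cdot H_1\cdots H_{n-1-j}=0$ for all nef and big classes $H_i$ on all models. For $j=d$, this number is nondecreasing in each $H_i$ for the pseudo-effective order, by \eqref{eq:mov}. It therefore lies between $0$ and a multiple of $\deg D=0$.

Assume the claim for some $j\geq 1$. The form $Q(x,y)=x\cdot y\cdot\theta^{j-1}\cdot H_1\cdots H_{n-1-j}$ has at most one positive eigenvalue, and $\theta$ is not in its kernel. We have $Q(\theta,\theta)\geq 0$ and $Q(P,\theta)=0$, and then $Q(P,P)\geq 0$ by \eqref{eq:mov}. So $P$ is a multiple of $\theta$ modulo the kernel. Hence the ratio
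\[
c=\frac{P\cdot\theta^{j-1}\cdot H_1\cdots H_{n-j}}{\theta^{j}\cdot H_1\cdots H_{n-j}}
\]
is independent of $H_{n-j}$, and by symmetry of all the $H_i$. Pulling the $H_i$ back by $f$ multiplies it by $\lambda$. Thus $c=0$, which is the claim for $j-1$. The case $j=0$ gives $P=0$.
\end{proof}

\subsection{Contraction}
Assume now that $(X,\Delta)$ is klt, that $K_X+\Delta\equiv 0$, that $h^1(\cO_X)=0$, and that $f$ is primitive.

\begin{lem}\label{lem:prim}
No curve of $\theta$-degree $0$ passes through a very general point of $X$. The divisor $\Delta$ is vertical. There are finitely many vertical prime divisors.
\end{lem}

\begin{proof}
The nef reduction of $\theta$ is a rational fibration which contracts all curves of $\theta$-degree $0$ through a very general point, and $\theta$ is trivial on its general fibers (\cite{BCE}, \cite[Theorem 2.1]{Am}). It is $f$-invariant and nonconstant, hence birational.

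Suppose $\deg\Delta>0$. Let $L$ be a rational class between $H+t\theta$ and $2H+t\theta$ for the nef order. By \cite{MM}, a general point lies on a rational curve $R$ with
\[
L\cdot R\leq 2n\,L^n/(\Delta\cdot L^{n-1}),
\]
and the right hand side is bounded as $t\to\infty$. The classes of these curves form a finite set, and $\theta\cdot R=O(1/t)$. So $\theta\cdot R=0$ for large $t$, a contradiction.

The rational functions with vertical polar divisor form an $f$-invariant field. Its transcendence degree is less than $n$, because big divisors have positive degree. By primitivity this field is $\C$. Since $h^1(\cO_X)=0$, the vertical prime divisors are then linearly independent in $N^1(X)$.
\end{proof}

\begin{pro}\label{pro:mmp}
There is a birational contraction $X\dashrightarrow Y$ onto a $\Q$-factorial klt variety with $K_Y\equiv 0$, which contracts exactly the vertical prime divisors. Moreover, $\theta$ and its image on $Y$ have the same pull-back to a common resolution.
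\end{pro}

Thus $f$ is a pseudo-automorphism of $Y$ with eigenclass $\theta$, and $Y$ has no vertical prime divisor.

\begin{proof}
Let $Z$ be the sum of the vertical prime divisors. Lemma~\ref{lem:hodge} gives $s_E(Z)=1$ for each component $E$ of $Z$. Fix a small rational $\delta>0$. Then, for all $t\geq 0$, the prime divisors with $\sigma_E(Z+\delta H+t\theta)>0$ are exactly the components of $Z$. Put $D=\eta(Z+\delta H)$ with $\eta>0$ small and rational. By \cite{BCHM}, a minimal model program with scaling for $K_X+\Delta+D+t\theta$ terminates and contracts exactly $Z$. In particular it contracts $\Delta$.

It remains to see that all its steps are $\theta$-trivial if $t$ is large. We use an argument of Shokurov (see \cite{Bi}). Let $w_1,\dots,w_r$ be Cartier divisors forming a basis of the smallest rational subspace that contains $\theta$. A curve is orthogonal to $\theta$ if and only if it is orthogonal to all the $w_i$. For small $\eta'>0$, each class $D\pm\eta'w_i$ is the log canonical class of a klt pair on $X$. As long as the steps are $\theta$-trivial, these pairs stay klt, the $w_i$ stay Cartier, and $\theta$ stays nef.

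Let $R$ be a curve of minimal degree in the next extremal ray. Then $D\cdot R<0$, and $(D\pm\eta'w_i)\cdot R\geq -2n$ by the bound on lengths of extremal rays. So the integers $w_i\cdot R$ are bounded by $2n/\eta'$, and $\theta\cdot R$ lies in a finite set independent of $t$ and of the step. Since $t\,\theta\cdot R<-D\cdot R\leq 2n$, we get $\theta\cdot R=0$ for large $t$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{par:reduction}
A finite cover is quasi-\'etale if it is \'etale in codimension $1$. By \cite[Theorem 1.5]{HP}, a projective klt variety with $K\equiv 0$ has a quasi-\'etale cover $A\times\prod Y_i$, where $A$ is abelian and each $Y_i$ is Calabi--Yau or irreducible symplectic in the sense of \cite{GGK}. We call the $Y_i$ \emph{irreducible factors}. They have canonical singularities and trivial canonical class; the other properties we need are recalled in \S\ref{par:setting}.

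\begin{thm}\label{thm:core}
Let $Y$ be a $\Q$-factorial irreducible factor of dimension $n$. Let $\theta$ be an eigenclass of a pseudo-automorphism $f$ of $Y$, of numerical dimension $d$. If $Y$ has no vertical prime divisor, then $d\geq n/2$.
\end{thm}

Let us deduce Theorem~\ref{thm:main}. If $h^1(\cO_X)>0$, the Albanese map is generically finite, by primitivity. A resolution of $X$ then has Kodaira dimension $0$, so $X$ is birational to an abelian variety \cite{Ka} and we are done.

Assume $h^1(\cO_X)=0$. The Perron--Frobenius theorem gives nonzero nef classes $\theta_\pm$ with $(f^{\pm1})^*\theta_\pm=\lambda_1(f^{\pm1})\theta_\pm$. Let $d_\pm$ be their numerical dimensions. By log-concavity of the dynamical degrees,
\[
\lambda_p(f)=\lambda_1(f)^p\quad(p\leq d_+),\qquad \lambda_{n-p}(f)=\lambda_1(f^{-1})^p\quad(p\leq d_-).
\]
In particular $d_++d_-\leq n$. If $d_+=d_-=n/2$, we obtain the second alternative of the theorem. Otherwise, after replacing $f$ by $f^{-1}$ if necessary, $\theta=\theta_+$ satisfies $d<n/2$. Pass to a small $\Q$-factorialization of $X$, then to the model $Y$ of Proposition~\ref{pro:mmp}, and consider the cover $A\times\prod Y_i\to Y$.

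Suppose $A=0$. Then $\theta=\sum\theta_i$ with $\theta_i$ nef on $Y_i$, and $\theta_i\neq0$ by Lemma~\ref{lem:prim}. The group $\pi_1(Y_{\rm reg})$ is finitely generated, so an iterate of $f$ lifts to the cover. The lift permutes the stable summands $T_{Y_i}$ of the tangent sheaf. A further iterate is therefore a product of pseudo-automorphisms of the $Y_i$, with eigenclasses $\theta_i$. A vertical prime divisor on $Y_i$ would give one on $Y$. Theorem~\ref{thm:core}, applied to small $\Q$-factorializations of the $Y_i$, gives $d\geq\sum\dim Y_i/2=n/2$, a contradiction.

So $A\neq0$. The subsheaf $T_A$ is the one generated by global vector fields, on this cover and on any further quasi-\'etale cover. It descends to an $f$-invariant foliation of $Y$ with algebraic leaves. By primitivity there is no factor $Y_i$. Hence
\begin{equation}\label{eq:kummer}
Y=A/G,
\end{equation}
where, after an isogeny, $G$ is a finite group that contains no nonzero translation and acts freely in codimension $1$. The subgroup $\pi_1(A)$ is characteristic in the crystallographic group $\pi_1(Y_{\rm reg})$. So $f$ lifts to a birational transformation of $A$, which is an automorphism. Thus $f$ is a Kummer example. \qed

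\section{Jets and invariant foliations}\label{sec:jets}

\subsection{Setting}\label{par:setting}
Until the end of Section~\ref{sec:wr}, we keep the hypotheses of Theorem~\ref{thm:core} and we assume $d<n/2$. In particular $n\geq3$. Put $U=Y_{\rm reg}$. A \emph{tensor bundle} is a bundle associated with the tangent bundle by a finite dimensional representation of the linear group. We use the following facts.

\begin{itemize}
\item[(Y1)] The sheaf $T_Y$ is stable for every polarization. Holomorphic tensors on $U$ are parallel for a K\"ahler metric whose complexified holonomy group $\G$ is ${\rm SL}_n(\C)$ or ${\rm Sp}_n(\C)$ \cite{GGK}.
\item[(Y2)] If $\cO_U(-D)$ embeds in a tensor bundle, then $D$ is pseudo-effective. This follows from \cite{CP}, applied to a resolution of $Y$.
\item[(Y3)] The variety $Y$ is an orbifold outside a subset of codimension $\geq 3$. Its orbifold Chern class satisfies $\hat c_2\cdot H^{n-2}\neq0$, because $Y$ is not a quasi-\'etale quotient of an abelian variety \cite{LT}.
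\item[(Y4)] There is $\kappa>0$ such that every pseudo-effective integral Weil divisor $D$ with $f^*D\equiv D$ and $\deg D<\kappa$ is torsion in $\Cl(Y)$.
\end{itemize}
For (Y4), note that $\Cl(Y)$ is finitely generated because $h^1(\cO_Y)=0$, and that by Lemma~\ref{lem:hodge} the degree is positive on all nonzero invariant pseudo-effective real classes.

Consider a sequence of ample $\Q$-divisors
\begin{equation}\label{eq:L}
L=L_t\equiv H_t+t\theta,\qquad t\to\infty,
\end{equation}
where $H_t$ converges to an ample class. The symbols $\lesssim$ and $\asymp$, and the constants $c,c',C$, may depend on the sequence but not on $t$. Multiples $kL$ are taken with $k$ large and divisible, after $t$ has been fixed. We have $L^n\asymp t^d$, and $CL-f^*L$ is $\Q$-effective for some $C$.

We work on three varieties: $W_0=U$, and for $i=1,2$ the bundle $\pi\colon W_i\to U^i$ of lines in the tangent bundle of $U^i$. Let $\xi=\cO_{W_i}(1)$. Given integers $q=q(t)>0$, put
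\[
B_0=L,\qquad B_1=L+q\xi,\qquad B_2=(L\boxtimes L)+q\xi .
\]
The differentials of $f$ and $f\times f$ act on $W_1$ and $W_2$ by pseudo-automorphisms that preserve $\xi$; we still denote them by $f$. The group $\C^*$ acts on $W_2$ by $[v_1,v_2]\mapsto[v_1,\zeta v_2]$. The open set $W_2^\circ=\{v_1\neq0,\,v_2\neq0\}$ is a $\C^*$-bundle over $W_1\times W_1$. The section ring of $B_i$ is that of a $\Q$-divisor on a smooth compactification of $W_i$ \cite[III.5.10]{Na}, so bigness and volume make sense.

\subsection{Successive minima}
Let $(W,B)$ be one of these pairs, with $B$ big. Let $N=\dim W$, and let $z\in W$ be very general. Denote by $\Bs_\tau(z)$ the common zero set of the sections of all $kB$ that vanish at $z$ to order $>\tau k$. Let $\Phi_\tau(z)$ be the union of its components through $z$. Put
\[
\eps_i=\inf\{\tau\;;\ \dim\Phi_\tau(z)\geq i\},\qquad w=\eps_N .
\]
Thus $0<\eps_1\leq\dots\leq\eps_N$, and a nonzero section of $kB$ has order at most $wk$ at $z$. These are the successive minima of \cite{AI}, in reverse order. They have the following properties \cite{EKL,AI}.
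\begin{itemize}
\item[(a)] A section of $kB$ of order $j$ at $z$ has order $\geq j-\tau k$ along $\Phi_\tau(z)$.
\item[(b)] The span of the leading forms at $z$ of the sections of $kB$ is stable under partial derivatives.
\item[(c)] $\eps_1\cdots\eps_N\leq\vol(B)\leq N!\,\eps_1\cdots\eps_N$.
\end{itemize}
Properties (a) and (b) are obtained by putting the section in a family parametrized by $z$ and differentiating with respect to $z$.

Choose a basis $(u_i)$ of $T_zW$ with $u_i$ in the tangent cone of $\Phi_\tau(z)$ for all $\tau>\eps_i$. By (a),
\begin{itemize}
\item[(d)] the leading form of a section of $kB$ has degree $\leq\eps_ik$ in the direction $u_i$.
\end{itemize}
We say that $B$ is \emph{balanced} if $\eps_1\asymp w$ as $t\to\infty$.

\begin{lem}\label{lem:bal}
If $B$ is balanced, then $\vol(B)\asymp w^N$. Moreover there is $c>0$ such that every monomial of degree $\leq cwk$ is the leading monomial at $z$ of a section of $kB$. In particular $kB$ generates the jets of order $\lfloor cwk\rfloor$ at $z$.
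\end{lem}

\begin{proof}
The first assertion is (c). Order the monomials by degree, then lexicographically. There are $h^0(kB)\gtrsim(wk)^N$ leading exponents, all in $[0,wk]^N$. For $c$ small, one of them has all its coordinates $\geq cwk$. By (b), every monomial dividing a leading monomial is a leading monomial.
\end{proof}

\subsection{Unbalanced classes}

\begin{pro}\label{pro:gap}
Let $(W,B)=(W_i,B_i)$. Assume that $B$ is big, that $CB-f^*B$ is $\Q$-effective for a constant $C$, and that $w\to\infty$. Suppose that $B$ is not balanced. Then $i\neq0$. Moreover, for infinitely many $t$, some $kB$ has a nonzero section of order $\geq wk/2$ along a very general fiber of $\pi$ if $i=1$, or along a very general $\C^*$-orbit if $i=2$.
\end{pro}

\begin{proof}
Along a subsequence there is an index $1\leq l<N$ with $\eps_l/w\to0$ and $\eps_{l+1}\geq cw$. Put $\tau=2\eps_l$, and let $t$ be large.

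\smallskip
\emph{Step 1: an invariant fibration.}
Let $\Phi$ be a component of $\Phi_\tau(z)$ of dimension $l$, and let $\tau\leq\tau'\leq cw/2$. Then $\Phi$ is also a component of $\Bs_{\tau+\tau'}(z)$. By (a), $\Bs_{\tau'}(z')\subset\Bs_{\tau+\tau'}(z)$ for all $z'\in\Phi$. A very general $z'\in\Phi$ is very general in $W$, so $\Phi_{\tau'}(z')$ has dimension $l$. Hence $\Phi_{\tau'}(z')=\Phi$.

Thus the $\Phi_{\tau'}(z)$ do not depend on $\tau'$ in this range, and they are the fibers of a rational fibration of $W$. Pull sections back by $f$ and multiply them by sections of multiples of $CB-f^*B$. This gives $f(\Phi_\tau(z))\subset\Phi_{C\tau}(f(z))$, so the fibration is $f$-invariant.

Let $\cD\subset T_W$ be its saturated tangent sheaf, and $\cN\subset\Omega_W$ its conormal sheaf. By (a), leading forms of sections of $kB$ have degree $\leq\tau k$ along $\cD$.

\smallskip
\emph{Step 2: the degree of $\cD$.}
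If $i=0$, let $\Gamma\subset U$ be a very general complete intersection curve for a large multiple of $L$. If $i\geq1$, take such a curve $\Gamma_0\subset U^i$, for $L$ or $L\boxtimes L$. By the Mehta--Ramanathan theorem, the tangent bundle of $U^i$ is semistable of degree $0$ on $\Gamma_0$. So $\xi$ is nef on $\pi^{-1}(\Gamma_0)$, with zero top self-intersection. We let $\Gamma$ be a very general complete intersection curve in $\pi^{-1}(\Gamma_0)$ for an ample class close to the ray of $\xi$. Then $(\xi\cdot\Gamma)/(B\cdot\Gamma)$ is as small as we wish. In all cases $T_W|_\Gamma$ is nef, by the Euler sequence; that is, $\mu_{\max}(\Omega_W|_\Gamma)\leq0$.

Restrict all sheaves to $\Gamma$, and take $z$ very general on $\Gamma$. Let $\cN/\cM$ be the last quotient of the Harder--Narasimhan filtration of $\cN$, and let $-\mu\leq0$ be its slope. Then
\[
\deg\cN\geq-N\mu,\qquad\mu_{\max}(\cM)\leq0,\qquad\mu_{\max}(\Omega_W/\cN)\leq N\mu .
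\]
For a section $\sigma$ of $kB$, let $e(\sigma)$ be the degree of its leading form along the annihilator $\cM^\perp\supsetneq\cD$. This number is additive under products. For a small constant $c'$, there is a section $\sigma_0$ of some $k_0B$ with $e(\sigma_0)\geq c'wk_0$. Otherwise, counting monomials in a basis that begins with $u_1,\dots,u_l$ and a vector of $\cM^\perp\setminus\cD$, we would get $\vol(B)\leq N!\,c'\eps_1\cdots\eps_l\,w^{N-l}$ from (d). This contradicts (c).

Filter the trivial bundle $H^0(2kB)\otimes\cO_\Gamma$ by the order of vanishing $j$ at the moving point of $\Gamma$, and then by $e$. The graded piece of index $(j,e)$ embeds in
\[
\Sym^{j-e}\cM\otimes\Sym^e(\Omega_W/\cM)\otimes 2kB,
\]
inside the part of degree $\leq2\tau k$ in $\Omega_W/\cN$. So its slope is at most $2k\,B\cdot\Gamma-\mu e+2k(N+1)\mu\tau$. The subspace $\sigma_0^{k/k_0}H^0(kB)$ shows that the pieces with $e\geq c'wk$ have total rank at least $h^0(kB)$. The degrees of all the pieces add up to $0$. Hence
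\[
\mu\,c'wk\;h^0(kB)\leq 2k\,\bigl(B\cdot\Gamma+(N+1)\mu\tau\bigr)\,h^0(2kB).
\]
Since $h^0(2kB)/h^0(kB)\to2^N$ and $\tau/w\to0$, we get $\mu\lesssim(B\cdot\Gamma)/w$. Therefore
\begin{equation}\label{eq:degD}
-c_1(\cD)\cdot\Gamma\leq-\deg\cN\lesssim(B\cdot\Gamma)/w .
\end{equation}

\smallskip
\emph{Step 3: $\cD$ is homogeneous.}
Every pseudo-effective class $D$ on $Y$ satisfies $\deg D\lesssim D\cdot L^{n-1}/L^n$. If $i=0$, then (Y2), (Y4) and \eqref{eq:degD} give $c_1(\cD)\equiv0$. This contradicts the stability of $T_Y$.

Let $i\geq1$. Let $\cV\subset\cD$ be the subsheaf tangent to the fibers of $\pi$, and let $\cS$ be the saturation of $\cD/\cV$ in $\pi^*T_{U^i}$. Let $R$ be the effective divisor along which $\det(\cD/\cV)\to\det\cS$ vanishes. Modulo multiples of $\xi$, the classes $-c_1(\cV)$, $-c_1(\cS)$ and $R$ are pulled back from $f$-invariant classes $D_1,D_2,D_3\in\Cl(U^i)=\Cl(Y)^i$.

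Pushing forward by $\pi$ embeds each $\cO(-D_j)$ in a tensor bundle. So the components of $D_j$ are pseudo-effective, by (Y2). The class $-c_1(\cD)$ equals $D_1+D_2+D_3$ modulo $\xi$. Letting $(\xi\cdot\Gamma)/(B\cdot\Gamma)$ tend to $0$ in \eqref{eq:degD}, we see that these components have degree $\lesssim1/w$. By (Y4), the $D_j$ are torsion.

Suitable powers of the Pl\"ucker sections of $\cV$ and $\cS$, and of the equation of $R$, are thus holomorphic tensors on $U^i$. They are parallel by (Y1). So $\cV$, $\cS$ and $R$ are invariant under parallel transport, and under $\G^i$ on each fiber of $\pi$. The group $\G$ is transitive on nonzero vectors. Hence $\G^i$ has an open orbit on the fiber, with complement of codimension $\geq2$, and $R=0$.

\smallskip
\emph{Step 4: $\cV\neq0$.}
Suppose $\cV=0$. Then $\cD\to\cS$ is an isomorphism, since both sheaves are reflexive. A nonzero vector $v$ is fixed by a maximal unipotent subgroup of $\G$, whose only fixed vectors are the multiples of $v$. So if $i=1$, the fiber of $\cS$ at $[v]$ contains $v$. If $i=2$, its fiber at $[v_1,v_2]\in W_2^\circ$ contains $(c_1v_1,c_2v_2)$, for constants with, say, $c_1\neq0$; in this case we fix $v_2$ and project to the first factor $W_1$.

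In both cases $\cD$ assigns algebraically, to each nonzero $v\in T_U$, a tangent vector to $W_1$ at $[v]$ that lifts $v$. Its homogeneous component of degree $1$ in $v$ is again a lift. In local coordinates that preserve the holomorphic volume form, this lift is $(v,-\gamma(v,v))$ modulo the radial vector, for a unique symmetric and trace-free $\gamma$. These $\gamma$ transform as Christoffel symbols. So $T_U$ has a holomorphic connection. By Hartogs' theorem it extends to the orbifold charts, and therefore $\hat c_2\cdot H^{n-2}=0$. This contradicts (Y3).

\smallskip
\emph{Step 5: conclusion.}
If $i=1$, then $\cV$ defines a $\G$-invariant rational fibration of $\P^{n-1}$ with fibers of positive dimension. By homogeneity it is a morphism, hence it is constant. So $\Phi$ contains the fiber of $\pi$ through $z$.

If $i=2$, the fiber of $\cV$ at $[v_1,v_2]$ contains a nonzero vector of $(\C^n\oplus\C^n)/\C(v_1,v_2)$ fixed by the product of the two unipotent groups. Such a vector is tangent to the $\C^*$-orbit. So $\Phi$ contains the orbit of $z$.

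Finally, by (a), a section of order $\geq3wk/4$ at $z$ has order $\geq wk/2$ along $\Phi$.
\end{proof}

\subsection{Two estimates}
Write $w_i$ for the number $w$ attached to $B_i$. Since $w_0^n\geq L^n\to\infty$, the proposition applies to $B_0$. So every sequence \eqref{eq:L} is balanced. Both $w_0$ and the Seshadri constant of $L$ at a very general point are $\asymp t^{d/n}$.

\begin{lem}\label{lem:c2}
$\hat c_2\cdot L^{n-2}\lesssim t^{-1}L^n$.
\end{lem}

\begin{proof}
Let $\tilde Y$ be a resolution which is crepant over the complement of a subset of codimension $3$. Restricting to a general surface section, which has Du Val singularities, we get $\hat c_2\cdot L^{n-2}\leq c_2(\tilde Y)\cdot L^{n-2}$. So it suffices to prove that
\begin{equation}\label{eq:top}
c_2(\tilde Y)\cdot\theta^d\cdot M^{n-d-2}\leq0
\end{equation}
for every ample Cartier divisor $M$ on $Y$.

Choose $t\to\infty$ such that $t\theta$ tends to $0$ modulo the lattice of Cartier classes. This gives Cartier divisors $L'$ with $L'-t\theta\to M$; they form a sequence of type \eqref{eq:L}. Let $O\subset\R^n$ be the Newton--Okounkov body of $L'$ defined by leading monomials at a very general point. It is convex, of volume $L'^n/n!$ \cite{KK}. By Lemma~\ref{lem:bal}, it contains a cube $[0,ct^{d/n}]^n$. Therefore
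\[
h^0(L')\leq\#(O\cap\Z^n)\leq\vol(O+[0,1]^n)\leq(1+o(1))\,L'^n/n! .
\]
On the other hand $h^0(L')=\chi(\tilde Y,L')$, by Kawamata--Viehweg vanishing. Apply the Riemann--Roch theorem, divide by $t^d$ and pass to the limit:
\[
\sum_{j=1}^{n-d}\frac{{\rm td}_j(\tilde Y)\cdot\theta^d\cdot M^{n-d-j}}{(n-d-j)!}\leq0 .
\]
Since $K_{\tilde Y}$ lies over a subset of codimension $\geq3$, it contributes nothing for $j=1,2$. Replacing $M$ by large multiples gives \eqref{eq:top}.
\end{proof}

\begin{lem}\label{lem:div}
Uniformly over the prime divisors $D$ of $Y$, $\ D\cdot L^{n-1}\gtrsim t^{-d/n}L^n$.
\end{lem}

\begin{proof}
For a large constant $C$, the class $C\alpha^*L-\beta^*L$ is the sum of a nef class and an effective exceptional divisor. Hence $f(D)\cdot L^{n-1}\lesssim D\cdot L^{n-1}$. Fix a monic polynomial in $\Z[x]$, of degree $r$, that annihilates the action of $f$ on $\Cl(Y)$.

If two of the divisors $D,f(D),\dots,f^r(D)$ coincide, apply (Y4) to the sum of the orbit of $D$. This gives $D\cdot L^{n-1}\gtrsim L^n$. Otherwise the polynomial gives a pencil whose members $D'$ satisfy $D'\cdot L^{n-1}\lesssim D\cdot L^{n-1}$. One of them passes through a very general point. The bound on the Seshadri constant gives $D'\cdot L^{n-1}\gtrsim t^{d(n-1)/n}$.
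\end{proof}

\section{Symmetric differentials}\label{sec:sym}

Fix a large $t$. Since $d<n/2$, the last two lemmas provide $\delta\asymp t^{-1/2}$ such that
\begin{equation}\label{eq:delta}
\hat c_2\cdot L^{n-2}\leq\delta^2L^n,\qquad D\cdot L^{n-1}\geq\delta L^n\quad\text{for every prime divisor } D .
\end{equation}
Let $E$ denote $T_U$ or $\Omega_U$, and let $r_a$ be the rank of $\Sym^aE$.

\begin{pro}\label{pro:sym}
There are constants $C_1,C_2$, depending only on $n$, with the following property. If $s\geq C_2\delta$ and $0\leq k\leq as$, then, as $a\to\infty$,
\begin{equation}\label{eq:lower}
h^0\bigl(U,\Sym^aE(kL)\bigr)\geq r_aL^n\Bigl(\frac{k^n}{n!}-C_1\delta^2s^{n-2}a^n-O(a^{n-1})\Bigr).
\end{equation}
\end{pro}

\subsection{Slices}
Choose $m$ large and divisible, and a very general flag $Y=Y_n\supset\dots\supset Y_1$ of complete intersections of members of $|mL|$. The integer $k$ will be a multiple of $m$. The curve $Y_1$ lies in $U$, and all tensor bundles are semistable of degree $0$ on it.

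Let $F$ be a subsheaf of a tensor bundle. Filter the sections of $F(kL)$ by their order $j$ along $Y_1$. The $j$-th graded piece embeds in the sum of $\binom{j+n-2}{n-2}$ copies of $H^0(Y_1,F((k-jm)L))$. This space is zero if $jm>k$, and otherwise has dimension at most $\rk(F)\,((k-jm)L\cdot Y_1+1)$. Hence, uniformly in $F$,
\begin{equation}\label{eq:upper}
h^0(U,F(kL))\leq\rk(F)\,\bigl(k^nL^n/n!+O(k^{n-1})\bigr).
\end{equation}
The analogous bound holds on the surface $S=Y_2$.

This surface lies in the orbifold locus of $Y$, where $E$ extends as an orbifold bundle. Say that $N(s)$ holds if $\cO(1)+sL$ is nef on the bundle of hyperplanes $\P(E|_S)$, for both choices of $E$. Clearly $N(s_0)$ holds for some $s_0$ independent of $m$, and we take $m\geq4s_0$. Proposition~\ref{pro:sym} follows from the next two lemmas.

\begin{lem}\label{lem:lift}
If $N(s)$ holds, then so does \eqref{eq:lower}.
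\end{lem}

\begin{proof}
Let $F$ be the reflexive extension of $\Sym^aE$ to $Y$. Put $\varphi_i(l)=(h^0-h^1)(Y_i,F(lmL))$. For $i\geq2$, the restriction of $F$ to $Y_i$ is reflexive, so $\varphi_i(l)=0$ for $l\ll0$. The restriction sequences give $\varphi_i(l)\geq\varphi_i(l-1)+\varphi_{i-1}(l)$. Therefore
\begin{equation}\label{eq:sum}
h^0(F(kL))\geq\sum_{j\geq0}\binom{j+n-3}{n-3}\,\varphi_2(k/m-j).
\end{equation}
If $l<-2as/m$, then $\varphi_2(l)=0$. Indeed $h^0$ vanishes by semistability. The vanishing of $h^1$ follows from duality, $N(s)$, and Kodaira's theorem on the orbifold $\P(E^*|_S)$.

For $l=O(a)$, the orbifold Riemann--Roch formula and the upper bound on $S$ give
\begin{align*}
\chi(S,F(lmL))&=r_a(mL)^n\,l^2/2-\tbinom{a+n}{n+1}\,\hat c_2\cdot(mL)^{n-2}+O(ar_a),\\
h^2(S,F(lmL))&\leq r_a(mL)^n\min(l,0)^2/2+O(ar_a).
\end{align*}
Since $\binom{a+n}{n+1}\leq r_aa^2$, we deduce from \eqref{eq:delta} that
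\[
\varphi_2(l)\geq r_a(mL)^n\bigl(\max(l,0)^2/2-(a\delta/m)^2-O(a)\bigr).
\]
Only the indices $j\leq3as/m$ contribute to \eqref{eq:sum}, and summing gives \eqref{eq:lower}.
\end{proof}

\subsection{Improving positivity}
As in \cite{ELN}, a lower bound on the tangent bundle allows us to remove base loci of small multiplicity.

\begin{lem}
There is $C_2=C_2(n)\geq 1$ such that $N(s)$ implies $N(s/2)$ for all rational $s$ with $C_2\delta\leq s\leq s_0$.
\end{lem}

\begin{proof}
Put $k=as/4$ and consider the linear system $|\cO(a)+kL|$ on $\P(E)$. Let $\Sigma_a\subset U$ be the image of the locus where all its members have multiplicity $\geq a/8$. We claim that $\Sigma_a$ has codimension $\geq2$ for some $a$.

Suppose not. Since $\Sigma_{ab}\subset\Sigma_a$, one prime divisor $D$ lies in all the $\Sigma_a$. The curve $Y_1$ is transverse to $D$. Return to the filtration that gave \eqref{eq:upper}, and consider an index $j\leq k/2m$; then $j\leq a/16$. The $j$-th graded piece consists of tuples of sections of
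\[
F_j=\Sym^aE((k-jm)L)|_{Y_1}
\]
which vanish to order $\geq a/16$ at a fixed point of $\P(E|_{Y_1})$ above each point of $D\cap Y_1$. Put
\[
e=\bigl\lfloor a\delta L^n/(32\,D\cdot L^{n-1})\bigr\rfloor .
\]
By \eqref{eq:delta}, $e\leq a/32$. Also $e\,D\cdot Y_1\leq(k/8)\,L\cdot Y_1$, so $H^1(F_j(-eD))=0$ by semistability. Hence the Taylor coefficients of order $<e$ along $Y_1$ and of order $<a/32$ along the fibers, at the chosen points, are independent linear forms on $H^0(F_j)$. They vanish on the graded piece, and there are at least $c_n\,a\delta\,r_a\,L\cdot Y_1$ of them. Summing over $j\leq k/2m$ gives
\[
h^0(\Sym^aE(kL))\leq r_a\frac{k^nL^n}{n!}\bigl(1-c'_n\,\delta/s+o(1)\bigr).
\]
Here $c_n,c'_n>0$ depend only on $n$. But by Lemma~\ref{lem:lift}, the relative defect is at most $4^nn!\,C_1\delta^2/s^2$. This is a contradiction if $C_2$ is large enough, and the claim is proved.

Now let $\Gamma$ be a smooth complete curve mapping to the orbifold $\P(E|_S)$, not into a fiber. Put $x=(\cO(1)\cdot\Gamma)/(L\cdot\Gamma)$, so that $x\geq-s$. By $N(s)$ and the Euler sequence, the restriction to $\Gamma$ of the tangent bundle of $\P(E)$ has minimal slope $\geq-2s\,L\cdot\Gamma$. Since $S\cap\Sigma_a$ is finite, some section of $\cO(a)+kL$ has order $j<a/8$ along $\Gamma$. Its $j$-jet is a nonzero map $\Sym^jT_{\P(E)}|_\Gamma\to(\cO(a)+kL)|_\Gamma$. Thus $ax+as/4\geq-2sj\geq-as/4$, that is, $x\geq-s/2$.
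\end{proof}

\section{The Wronskian}\label{sec:wr}

\subsection{Volumes}
Choose $q=q(t)$ such that $q/t^{d/n}\to\infty$ and $q/t^{1/2}\to0$, and put $\eta=2^{-n-1}$. By Proposition~\ref{pro:sym}, for $t$ large and then $k$ large,
\begin{equation}\label{eq:many}
h^0(\Sym^aE(kL))\geq(1-\eta)\,r_a\,k^nL^n/n!\qquad(kq/3\leq a\leq2kq).
\end{equation}
The decomposition of $H^0(kB_2)$ into $\C^*$-weights is
\begin{equation}\label{eq:weights}
H^0(W_2,kB_2)=\bigoplus_{a+b=kq}H^0(W_1,a\xi+kL)\otimes H^0(W_1,b\xi+kL).
\end{equation}
Together with \eqref{eq:upper}, this gives $\vol(B_1)\asymp q^{n-1}t^d$ and $\vol(B_2)\gtrsim q^{2n-1}t^{2d}$. Setting $\varrho=q/t^{d/n}$, we obtain
\[
\vol(B_1)^{\frac1{\dim W_1}}\asymp\varrho^{\frac{n-1}{2n-1}}\,w_0,\qquad
\vol(B_2)^{\frac1{\dim W_2}}\gtrsim\varrho^{\frac{2n-1}{4n-1}}\,w_0 .
\]
The second exponent of $\varrho$ is larger than the first. By \eqref{eq:many}, $L+2q\xi$ is $\Q$-effective on $W_1$. It follows that $CB_i-f^*B_i$ is $\Q$-effective for a constant $C$. So Proposition~\ref{pro:gap} applies to $B_1$ and $B_2$.

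\begin{lem}
The classes $B_1$ and $B_2$ are balanced, and $w_2/w_1\to\infty$.
\end{lem}

\begin{proof}
The volume estimate shows that $w_1/w_0\to\infty$. Suppose that $B_1$ is not balanced. Then a nonzero section $\sigma$ of $\Sym^{kq}\Omega_U(kL)$ has order $\geq w_1k/2$ at a very general point of $U$. Taking powers, we may assume that $k$ is large.

By \eqref{eq:upper} and \eqref{eq:many}, the sections of $\Sym^{kq}\Omega_U(kL)$ generate a subsheaf of rank $\geq(1-2\eta)r_{kq}$. Those of $\Sym^{2kq}T_U(kL)$ generate a subsheaf of corank $\leq2\eta\,r_{2kq}<(1-2\eta)r_{kq}$. So there are sections $\sigma'$ and $\sigma''$ of these two bundles such that the contraction $\langle\sigma\sigma',\sigma''\rangle$ is a nonzero section of $3kL$. This gives $w_1\leq6w_0$, a contradiction.

Thus $B_1$ is balanced, and the volume estimates give $w_2/w_1\to\infty$. For $0\leq a\leq kq$, the class $2kB_1-(a\xi+kL)$ is $\Q$-effective. Hence, at a very general point of $W_1$,
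\begin{equation}\label{eq:order}
\text{every nonzero section of $a\xi+kL$ has order at most $2kw_1$.}
\end{equation}
Suppose that $B_2$ is not balanced. Then a nonzero section of $kB_2$ has order $\geq w_2k/2$ along a very general $\C^*$-orbit. The same is true of its components in \eqref{eq:weights}. By \eqref{eq:order}, a nonzero component has order at most $4kw_1$ at a very general point of $W_1\times W_1$. So $w_2\leq8w_1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:core}}
By Lemma~\ref{lem:bal}, $kB_2$ generates the jets of order $j=\lfloor cw_2k\rfloor$ at a very general point of $W_2$. The bundle of $j$-jets has rank $\rho\asymp j^{4n-1}$. Choose a space $V\subset H^0(kB_2)$ of dimension $\rho$ that generates it at this point. The determinant of the jet map is a nonzero section $\Theta$ of
\[
\rho\Bigl(kB_2+\frac j{4n}K_{W_2}\Bigr)=\rho k\,(L\boxtimes L)+\rho\,(kq-j/2)\,\xi ,
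\]
because $K_{W_2}=-2n\xi$.

For $\zeta\in\C^*$, let $\Lambda_\zeta\subset W_2^\circ$ be the set of points $[v,\zeta v]$ above the diagonal of $U\times U$. It is a copy of $W_1$, of codimension $2n$, and $B_2$ restricts to $q\xi+2L$ on it. Its conormal bundle is an extension of $\cO$ by $\Omega_{W_1}$. So the restriction of $kB_2$ to the neighborhood of order $2j-1$ of $\Lambda_\zeta$ is filtered by bundles
\[
\Sym^{a}\pi^*\Omega_U\otimes\Sym^{b}\Omega_{W_1/U}\otimes(kq\xi+2kL),
\]
of total rank $\lesssim j^{2n}$. The sheaf $\Omega_{\P^{n-1}}$ embeds in a trivial bundle of the same rank. Hence the direct image on $U$ of such a piece, of rank $r$, is a tensor bundle of rank $\leq r\,r_{kq}$, twisted by $2kL$. By \eqref{eq:upper}, the number of conditions for a section of $kB_2$ to vanish to order $2j$ along $\Lambda_\zeta$ is
\[
\lesssim j^{2n}(kq)^{n-1}k^nt^d\asymp j^{2n}(kw_1)^{2n-1}\asymp\rho\,(w_1/w_2)^{2n-1}.
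\]
For large $t$ this is less than $\rho/2$.

Thus $V$ has a basis in which at least half of the elements vanish to order $2j$ along $\Lambda_\zeta$. Their $j$-jets vanish to order $j$. So $\Theta$ has order $\geq j\rho/2$ along $\Lambda_\zeta$, for every $\zeta$. The union of the $\Lambda_\zeta$ is the preimage of the diagonal of $W_1\times W_1$. Hence a nonzero weight component of $\Theta$ is a section on $W_1\times W_1$ of order $\geq j\rho/2$ along the diagonal.

Restrict this component to $W_1\times\{z\}$, with $z$ very general. We get a nonzero section of $a\xi+\rho kL$, with $0\leq a\leq\rho kq$, of order $\geq j\rho/2$ at $z$. By \eqref{eq:order}, $j\leq4kw_1$. This contradicts $w_2/w_1\to\infty$. Theorem~\ref{thm:core}, and with it Theorem~\ref{thm:main}, is proved. \qed

\section{Constraints on Kummer examples}

We now prove Corollary~\ref{cor:main}. Let $X$ be a simply connected projective manifold of Calabi--Yau type and of odd dimension $n$. Let $f$ be a primitive automorphism of $X$ with positive entropy. By \S\ref{par:reduction}, there is a birational contraction $X\dashrightarrow Y=A/G$ as in \eqref{eq:kummer}, and $f$ lifts to $A$. We study $G$ through ages, as in \cite{KL,Ga}.

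\subsection{Ages}
Let $F$ be the linear part of an iterate of the lift that commutes with $G$. For $P\in\Z[x]$, the abelian subvariety $P(F)A$ is stable under the linear parts of $G$ and $f$. By primitivity it is $0$ or $A$. So $K=\Q[F]$ is a field, and its degree $e$ divides $2\dim A'$ for every $F$-invariant abelian subvariety $A'$.

Since $F$ is a unit of infinite order, $K$ is neither $\Q$ nor imaginary quadratic. It is not real quadratic, because $n$ is odd. As $e$ divides $2n$, its odd part $e_0$ is at least $3$. This number $e_0$ divides the dimension of every such $A'$.

Let $g\neq1$ be an element of $G$ with a fixed point, and with eigenvalues $\exp(2\pi ix_j)$, $0\leq x_j<1$. Its \emph{age} is $\sum x_j$. Put $A_g=(g-1)A$, where $g$ stands for its linear part. Up to isogeny, $A_g$ is a product of $F$-invariant blocks, on each of which the eigenvalues of $g$ have a given order $m\geq2$. Write $\|x\|$ for the distance from $x$ to $\Z$. M\"obius inversion gives
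\[
\sum_{a\in(\Z/m\Z)^*}\Bigl\|\frac am\Bigr\|=\frac{\varphi(m)}4-\frac14\sum_{l\mid m,\ l\text{ odd}}\frac{\mu(m/l)}l\ \geq\ \frac{\varphi(m)-1}4 .
\]
With a direct check for $m=2,3,4,6$, this shows that the mean of $\|a/m\|$ is at least $1/6$, with equality only for $m=6$. Since $g$ acts on $H_1(A,\Q)$, we obtain
\begin{equation}\label{eq:age}
{\rm age}(g)\geq\dim(A_g)/6 .
\end{equation}

The variety $Y$ is not terminal. Otherwise $X\dashrightarrow Y$ would contract no divisor, and $\pi_1(X)=\pi_1(Y_{\rm reg})$ would be infinite. By the Reid--Tai criterion, some $g$ has age $\leq1$. Then $e_0$ divides both $n$ and $\dim A_g\leq6$. So $n$ is divisible by $3$ or $5$. This proves assertion (2).

\subsection{Calabi--Yau manifolds}
Assume now that $X$ is a Calabi--Yau manifold and that $n\geq5$. No curve of $Y$ has $\theta$-degree $0$, since its translates in $A$ would contradict Lemma~\ref{lem:prim}. By Proposition~\ref{pro:mmp}, a curve of a common resolution that is contracted in $X$ is then contracted in $Y$. So $X\to Y$ is a morphism, hence a crepant resolution, and $G$ preserves the volume form of $A$.

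Call $g\in G$ \emph{junior} if it has a fixed point and age $1$. Two facts will be used.
\begin{itemize}
\item Every nontrivial stabilizer contains a junior element. Indeed, a singular point which is terminal and $\Q$-factorial has no crepant resolution.
\item The junior elements generate $G$. Indeed, let $G'$ be the subgroup they generate. It contains the inertia groups of all crepant divisors \cite{IR}. So $A/G'\to Y$ induces a cover of $X$ which is unramified in codimension $1$, hence trivial.
\end{itemize}

Let $g$ be junior. By \eqref{eq:age}, either $g$ acts on $A_g$ with type $\frac16(1,1,1,1,1,1)$, or $A_g$ is a single block of dimension $3$ or $5$. In the latter case $m$ is odd, since an odd number of odd integers cannot add up to an even one. Also $\varphi(m)$ divides $6$ or $10$, so $m\in\{3,7,9,11\}$. Inspection leaves the types $\frac13(1,1,1)$ and $\frac17(1,2,4)$. In particular $e\in\{3,6\}$.

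\smallskip
\emph{There is no junior element of order $6$.}
Let $g$ be one, and take a fixed point of $g$ as origin. Then $g-1$ is an automorphism of $A_g$, so $A=A_g\times A^g$. The fixed locus of $g^3$ has $2^{12}$ components $\{b\}\times A^g$, with $2b=0$. Each of them is fixed pointwise by a junior element $h$, and $g$ itself fixes only one.

The elements of $G$ whose linear part is trivial on $A^g$ form a finite group of linear transformations of $H_1(A_g,\Q)$. This space has dimension $2$ over a sextic field: $K$ if $e=6$, and $K[g]$ if $e=3$. Each $h\neq g$ acts on it as a reflection of order $3$ or $7$. By the classification of the finite subgroups of ${\rm PGL}_2(\C)$, such reflections have at most $20$ mirrors. So they generate at most $40$ cyclic groups. Each of these has odd order and fixes at most $2^6$ of the points $b$. This is impossible, since $1+40\cdot2^6<2^{12}$.

\smallskip
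\emph{The group $G$ is a reflection group.}
If $e=6$, let $M$ be an eigenspace of $F$ in $H_1(A,\C)$. If $e=3$, let $M$ be the eigenspace of $F$ in the Lie algebra of $A$ for a real eigenvalue. Then $\dim_\C M=n/3$. An endomorphism that commutes with $F$ and has an image of dimension $3j$ has rank $j$ on $M$. So $G$ acts faithfully on $M$, and is generated by reflections of order $3$ or $7$.

This representation is irreducible. Otherwise, the $A_g$ belonging to one irreducible factor would span a proper $G$-invariant abelian subvariety, on which every junior element has determinant $1$. This would give a $G$-invariant holomorphic form of degree strictly between $0$ and $n$ on $A$, hence one on $X$.

\smallskip
\emph{Conclusion.}
By \cite{ST}, the only irreducible reflection groups of rank $\geq3$ generated by reflections of order $>2$ are $G_{25}$ and $G_{32}$, of ranks $3$ and $4$. As $n/3$ is odd and larger than $1$, we get $n=9$ and $G=G_{25}$. This group has $12$ mirrors and a center of order $3$. Each reflection $g$ satisfies $ghg=hgh$ for some reflection $h$ that does not commute with it.

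This relation implies that $(g-1)(h-1)$ acts on $A_g$ as the automorphism $-g$. So $g-1\colon A\to A_g$ has a section, and its kernel is connected, of dimension $6$. A generator of the center has $3^9$ fixed points on $A$. Each of them is fixed by a junior element. But each of the $12$ fixed loci of reflections contains at most $3^6$ of these points, and $12\cdot3^6<3^9$. This contradiction proves assertion (1). \qed

\end{document}
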